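\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\til}{\widetilde}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rico}{\mathrm{Ric}^{\circ}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\,\mathrm{dv}_g}

\begin{document}
\title[Compactness of isospectral sets]{Compactness of isospectral sets for Laplace and Dirac type operators}
\author{Claude}
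\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the closed Riemannian three-manifolds with a given Laplace spectrum form a compact set in the $C^\infty$ topology, and therefore have finitely many diffeomorphism types. No geometric assumption is made. The same holds for the conformal Laplacian and for the Dirac type operator $d+d^*$. The proof rests on an estimate valid in all dimensions: in an isospectral family, the injectivity radius is at least the curvature scale raised to any power larger than $1$, up to a constant. It also shows that in every dimension the spectra of finitely many connection Laplacians determine a compact set of manifolds. For the spin Dirac operator in dimension three, collapse is the only obstruction to compactness, and it occurs for disconnected manifolds.
\end{abstract}

\maketit​le

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq 2$, not assumed to be connected, and denote by $\Rm$, $\Ric$ and $\scal$ its curvature tensor, Ricci tensor and scalar curvature. Throughout, $P=P_g$ is one of the following operators:
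\begin{enumerate}
\item[(i)] $\Delta+\xi\,\scal$ on functions, where $\Delta=d^*d$ and $\xi\in\rr$ is fixed (the value $\xi=\frac{n-2}{4(n-1)}$ gives the conformal Laplacian);
\item[(ii)] the square of $d+d^*$, the Dirac operator of the Clifford module $\Lambda^*M$;
\item[(iii)] the square of the Dirac operator $D$ on spinors, when $M$ is spin.
\end{enumerate}
We want to know how far $g$ can degenerate while the spectrum of $P_g$ stays fixed. Both the mechanism behind the answer and the special role of the third operator can be seen on flat tori.

\subsection*{Example: flat tori}
A spin structure on $M=\rr^3/\Lambda$ is a character $\eps:\Lambda\to\{\pm1\}$, and Poisson summation gives
\begin{align*}
\Tr\, e^{-t\Delta}=\frac{\vol(M)}{(4\pi t)^{3/2}}\sum_{v\in\Lambda}e^{-|v|^2/4t},&&
\Tr\, e^{-tD^2}=\frac{2\,\vol(M)}{(4\pi t)^{3/2}}\sum_{v\in\Lambda}\eps(v)e^{-|v|^2/4t}.
\end{align*}
The expansions as $t\to0$ only involve the term $v=0$, so their coefficients do not see short closed geodesics. For the Laplacian the remainder does see them. It is a sum of positive terms, and it is large as soon as $\sqrt t$ reaches the length of the shortest vector of $\Lambda$.

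For $D$ the signs allow cancellations. Let $X^\pm(\ell)=\rr^3/(\zz^2\oplus\ell\zz)$, with $\eps=1$ on $\zz^2$ and $\eps(0,0,\ell)=\pm1$. The frequencies in the last variable run over $\frac{2\pi}{\ell}\zz$ for $X^+(\ell)$ and over $\frac{2\pi}{\ell}(\zz+\frac12)$ for $X^-(\ell)$. Hence $X^+(\ell)\sqcup X^-(\ell)$ and $X^+(2\ell)$ have the same Dirac spectrum, and the manifolds
\begin{equation}\label{tori}
X^-(2^{-1})\sqcup X^-(2^{-2})\sqcup\dots\sqcup X^-(2^{-k})\sqcup X^+(2^{-k}),\qquad k\geq1,
\end{equation}
are all Dirac isospectral to $X^+(1)$, although their injectivity radii tend to $0$.

\subsection*{Isospectral sets}
On a manifold with boundary, the Calder\'on projector constructed by Guillarmou, Moroianu and Park \cite{GMP} records the Cauchy data of all harmonic spinors, and one may hope to recover the geometry from boundary data of this kind \cite{KL,Va}. On the boundary itself, scattering theory produces families of conformally covariant operators, whose first members are $D$ and the conformal Laplacian \cite{GMP,GZ}. The spectrum of one operator on a closed manifold is much poorer information. There are isospectral manifolds which are not isometric \cite{Su}, and even continuous families of them \cite{GW}. The natural substitute for uniqueness is compactness.

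Following work of Melrose \cite{Me} on plane domains, Osgood, Phillips and Sarnak \cite{OPS} proved in 1988 that isospectral sets of closed surfaces are compact in the $C^\infty$ topology. They used the heat invariants together with the determinant of the Laplacian and uniformization. In dimension three, compactness has since been obtained under additional hypotheses, each of which prevents collapse. Brooks, Perry and Yang \cite{BPY} and Chang and Yang \cite{CY} worked in a fixed conformal class. Anderson \cite{An} assumed a lower bound on the length of the shortest closed geodesic. Brooks, Perry and Petersen \cite{BPP1,BPP2} imposed conditions on the curvature, or inequalities on the spectrum, which control the Sobolev constant. In arbitrary dimension, Zhou \cite{Zh} proved compactness under a uniform bound on the sectional curvature. To our knowledge, neither compactness nor the finiteness of the number of topological types was known unconditionally in any dimension above two.

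\subsection*{Uniform heat asymptotics}
We need two definitions. A family $\cF$ of closed Riemannian $n$-manifolds is \emph{relatively compact} if every sequence in $\cF$ has a subsequence $(M_i,g_i)$ for which there are diffeomorphisms $\phi_i:M\to M_i$ such that $\phi_i^*g_i$ converges in $C^\infty$ to a Riemannian metric on $M$. It is \emph{compact} if, in addition, the limits belong to $\cF$.

The \emph{heat invariants} $a_j(g)$ of $P$ are defined by the expansion
\[(4\pi t)^{n/2}\,\Tr\,e^{-tP_g}\sim\sum_{j\geq0} a_j(g)t^j,\qquad t\to0.\]
We say that $\cF$ has \emph{uniform heat asymptotics} for $P$ if for every integer $N\geq0$ there is a constant $C_N$ such that
\begin{equation}\label{uha}
\Big|(4\pi t)^{n/2}\,\Tr\,e^{-tP_g}-\sum_{j<N}a_j(g)t^j\Big|\leq C_Nt^N\qquad\textrm{for all }(M,g)\in\cF,\ 0<t\leq1.
\end{equation}
This implies $|a_N(g)|\leq C_N$, so in particular the volume is bounded. An isospectral family has uniform heat asymptotics, because the left hand side does not depend on $g$.

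\begin{theorem}\label{th1}
Let $n=3$, and let $P$ be either $\Delta+\xi\,\scal$ with $\xi\neq\frac16$ (for instance the Laplacian or the conformal Laplacian), or $(d+d^*)^2$.
\begin{enumerate}
\item A family of closed Riemannian three-manifolds is relatively compact if and only if it has uniform heat asymptotics for $P$.
\item The set of all closed Riemannian three-manifolds on which $P$ has a given spectrum is compact. In particular it contains only finitely many diffeomorphism types.
\end{enumerate}
\end{theorem}

The usual route is to bound a Sobolev constant first, and then to extract curvature estimates from the heat invariants. Instead, we allow all estimates to degenerate and keep track of the rates. The heat invariants, combined with interpolation inequalities of Hamilton \cite{Ha1} whose constants do not depend on the metric, control the derivatives of the curvature up to an arbitrarily small power of the injectivity radius. Suppose that the injectivity radius $r$ is smaller than the curvature scale by a power. At times $t$ close to $r^2$, each further term of the heat expansion then gains a power of $r$, and after enough terms the remainder is smaller than the contribution of the short geodesic loops. That contribution is positive, as on a torus, and this contradicts \eqref{uha}. The fact that the spectrum rules out collapse when the curvature is bounded is Zhou's theorem \cite{Zh}, and Section \ref{loops} is a quantitative form of it. Neither determinants nor uniformization are used, and the argument also reproves the theorem of \cite{OPS}.

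\subsection*{Higher dimensions}
Define the \emph{curvature scale} of $(M,g)$ by
\[\rho=\rho(g):=\big(1+\max_M|\Rm|\big)^{-1/2}.\]
Theorem \ref{th1} will follow from the next statement, since in dimension three $a_2$ controls $\int_M|\Rm|^2$.

\begin{theorem}\label{th2}
Let $n\geq2$, let $P$ be of type {\rm (i)} or {\rm (ii)}, and let $\cF$ be a family of closed Riemannian $n$-manifolds with uniform heat asymptotics for $P$.
\begin{enumerate}
\item[(a)] For every $\delta>0$ and $j\geq0$ there are $c,C>0$ such that, for all $(M,g)\in\cF$,
\begin{align*}\inj(M,g)\geq c\rho^{1+\delta},&&|\nabla^j\Rm|\leq C\rho^{-2-j-\delta}.\end{align*}
\item[(b)] If $\int_M|\Rm|^p\dv$ is bounded on $\cF$ for some $p>n/2$, then $\cF$ is relatively compact.
\end{enumerate}
\end{theorem}

The integral bound in (b) can itself be read from finitely many spectra. This gives an unconditional result in every dimension.

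\begin{cor}\label{cor3}
Let $n\geq2$ and $m=\lfloor n/4\rfloor+1$. The set of closed Riemannian $n$-manifolds on which the operators $\nabla^*\nabla$ on tensors of rank $0,1,\dots,m$ have given spectra is compact, and contains only finitely many diffeomorphism types.
\end{cor}

For $4\leq n\leq7$ it thus suffices to know the spectra on functions, on $1$-forms and on $2$-tensors.

\subsection*{The spin Dirac operator}
By \eqref{tori}, Theorem \ref{th1} is false for $D^2$. The collapse seen in this example is the only way in which it can fail.

\begin{theorem}\label{th4}
A family of closed Riemannian spin three-manifolds with the same Dirac spectrum is relatively compact if and only if its injectivity radius is bounded below.
\end{theorem}

\subsection*{Cases left open}
We do not know whether \emph{connected} Dirac isospectral three-manifolds can collapse. Nor do we obtain compactness from the scalar Laplacian alone when $n\geq4$. For $n=4$, the invariant $a_2$ provides exactly the excluded exponent $p=n/2$ of Theorem \ref{th2}.

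\section{Heat invariants and derivatives of the curvature}\label{invariants}

In this section $P$ may be of any of the three types. We first recall what is needed about heat invariants. Write $P=\nabla^*\nabla+W$ on the corresponding bundle $E$. Let $\Omega$ be the curvature of $E$, and let $\tau=\tr/\rk E$ be the normalized fiber trace. Both $W$ and $\Omega$ depend linearly on $\Rm$. With the notation $\Omega\cdot\Omega=\sum_{a,b}\Omega_{ab}\Omega_{ab}$, the Weitzenb\"ock and Lichnerowicz formulas give
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
&\tau(W)&\tau(W^2)&\tau(\Omega\cdot\Omega)\\ \hline
\textrm{(i)}&\xi\,\scal&\xi^2\scal^2&0\\
\textrm{(ii)}&\frac14\scal&\frac1{16}(\scal^2+|\Rm|^2)&-\frac14|\Rm|^2\\
\textrm{(iii)}&\frac14\scal&\frac1{16}\scal^2&-\frac18|\Rm|^2
\end{array}
\]
The same identities hold with $\nabla^k$ applied to each factor.

One has $a_j=\int_Mu_j\dv$, where $u_0=\rk E$ and $u_j$ is a universal linear combination of complete contractions
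\begin{equation}\label{monomial}
\nabla^{k_1}\Rm*\dots*\nabla^{k_q}\Rm,\qquad \sum_{i=1}^q(k_i+2)=2j,
\end{equation}
see \cite{Gi2}. In particular
\[\frac{u_2}{\rk E}=\frac{5\,\scal^2-2|\Ric|^2+2|\Rm|^2}{360}-\frac{\scal\,\tau(W)}{6}+\frac{\tau(W^2)}{2}+\frac{\tau(\Omega\cdot\Omega)}{12}.\]
Let $\Rico$ be the trace-free Ricci tensor. In dimension three $|\Rm|^2=4|\Rico|^2+\frac13\scal^2$, and so
\begin{equation}\label{u2}
u_2=\begin{cases}
\frac1{60}|\Rico|^2+\frac12(\xi-\frac16)^2\scal^2&\textrm{in case (i)},\\
\frac7{15}|\Rico|^2+\frac1{18}\scal^2&\textrm{in case (ii)},\\
-\frac1{20}|\Rico|^2&\textrm{in case (iii)}.
\end{cases}
\end{equation}

Let $n$ be arbitrary again, $j\geq3$ and $k=j-2$. We write $\equiv$ for equality modulo a universal linear combination of integrals of terms \eqref{monomial} with $q\geq3$. The leading terms of the heat invariants were computed by Gilkey \cite{Gi1} and by Branson, Gilkey and {\O}rsted \cite{BGO}:
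\begin{equation}\label{bgo}
\begin{split}
a_j\equiv(-1)^jc_j\,\rk E\int_M\Big\{&(j^2-j-1)|\nabla^k\scal|^2+2|\nabla^k\Ric|^2\\
&-4(2j+1)(j-1)\langle\nabla^k\scal,\nabla^k\tau(W)\rangle\\
&+2(2j+1)\tau(\nabla^k\Omega\cdot\nabla^k\Omega)+4(4j^2-1)\tau(\nabla^kW\cdot\nabla^kW)\Big\}\dv,
\end{split}
\end{equation}
where $c_j^{-1}=2^{j+1}\cdot1\cdot3\cdots(2j+1)$.

\begin{lemma}\label{coercive}
There is $k_0=k_0(n)$ such that for $k\geq k_0$
\[\|\nabla^k\Rm\|_{L^2}^2\leq C|a_{k+2}|+C\sum\int_M|\nabla^{k_1}\Rm|\cdots|\nabla^{k_q}\Rm|\dv .\]
The sum runs over $3\leq q\leq k+2$ and $0\leq k_i\leq k$ with $\sum k_i=2k+4-2q$, and $C$ does not depend on $(M,g)$.
\end{lemma}
\begin{proof}
The second Bianchi identity and integration by parts give
\[4\int_M|\nabla^k\Ric|^2\dv\equiv\int_M\big(|\nabla^k\Rm|^2+|\nabla^k\scal|^2\big)\dv.\]
The integrand in \eqref{bgo} can therefore be replaced by $\alpha_j|\nabla^k\Rm|^2+\beta_j|\nabla^k\scal|^2$, where
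\[(\alpha_j,\beta_j)=\begin{cases}
\big(\frac12,\ 4(4j^2-1)(\xi-\frac{j-1}{4j-2})^2-\frac1{4j-2}\big)&\textrm{in case (i)},\\
\big(j^2-j-\frac14,\ \frac14\big)&\textrm{in case (ii)},\\
\big(-\frac{2j-1}{4},\ \frac14\big)&\textrm{in case (iii)}.
\end{cases}\]
Since $|\nabla^k\scal|\leq n|\nabla^k\Rm|$, this form is definite in $\nabla^k\Rm$ when $j$ is large. A term \eqref{monomial} with $q\geq3$ contains at most $2k-2$ derivatives in all. If one of its factors carries more than $k$ of them, we integrate by parts until that factor carries exactly $k$.
\end{proof}

We also use two inequalities of Hamilton \cite[Corollaries 12.6 and 12.7]{Ha1}. For a tensor $T$ on a closed manifold and $0\leq i\leq k$,
\begin{align}
\|\nabla^iT\|_{L^{2k/i}}&\leq C\|T\|_{L^\infty}^{1-i/k}\|\nabla^kT\|_{L^2}^{i/k},\label{ham1}\\
\|\nabla^iT\|_{L^2}&\leq C\|T\|_{L^2}^{1-i/k}\|\nabla^kT\|_{L^2}^{i/k}.\label{ham2}
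\end{align}
Here $C$ depends only on $n$ and $k$, and not on the metric.

\begin{prop}\label{derivatives}
Let $\cF$ be a family of closed $n$-manifolds on which each heat invariant of $P$ is bounded. For all $k\geq k_0$, $j\geq0$ and $\eta>0$ there is $C$ such that on $\cF$
\begin{align}
\|\nabla^k\Rm\|_{L^2}&\leq C\rho^{-2-k},\label{L2}\\
\|\nabla^j\Rm\|_{L^\infty}&\leq Cr^{-\eta}\rho^{-2-j},\qquad\textrm{where }r:=\min(\inj(M,g),\rho).\label{Linfty}
\end{align}
\end{prop}
\begin{proof}
Put $X=\|\nabla^k\Rm\|_{L^2}$. Consider one term of the sum in Lemma \ref{coercive}, and set
\[s=\frac{1}{2k}\sum k_i=1-\frac{q-2}{k}\in[0,1),\qquad\textrm{so that}\quad q-2s=(k+2)(1-s).\]
By H\"older's inequality, \eqref{ham1} and $|\Rm|\leq\rho^{-2}$, this term is at most
\[C\,\vol(M)^{1-s}\rho^{-2(q-2s)}X^{2s}=C\big(\vol(M)\rho^{-2k-4}\big)^{1-s}X^{2s}.\]
The volume and $a_{k+2}$ are bounded and $\rho\leq1$, so Young's inequality gives \eqref{L2}.

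Inserting \eqref{L2} into \eqref{ham1}, we get $\|\nabla^j\Rm\|_{L^{2k/j}}\leq C\rho^{-2-j}$ for all large $k$. As the volume is bounded, it follows that
\[\|\nabla^j\Rm\|_{L^p}\leq C_{j,p}\,\rho^{-2-j}\qquad\textrm{for all }j\geq0,\ 1\leq p<\infty.\]
By Rauch's comparison theorem, normal coordinates on any ball of radius $r$ are bi-Lipschitz with a universal constant. For $p>n$, Morrey's inequality on such balls gives
\[\|f\|_{L^\infty}\leq Cr^{-n/p}\big(\|f\|_{L^p}+r\|df\|_{L^p}\big).\]
Apply this to $f=|\nabla^j\Rm|$, for which $|df|\leq|\nabla^{j+1}\Rm|$, and take $p\geq n/\eta$. Since $r\leq\rho\leq1$, we obtain \eqref{Linfty}.
\end{proof}

\section{The heat kernel beyond the injectivity radius}\label{loops}

In this section $P$ is of type (i) or (ii), and $H_t(y,x)$ is the kernel of $e^{-tP}$. The geodesic loops at $x\in M$ are parametrized by the sets
\[\Gamma_x(s):=\{v\in T_xM;\ 0<|v|\leq s,\ \exp_xv=x\}.\]
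For $v\in\Gamma_x(s)$ we denote by $A_v\in{\rm O}(T_xM)$ the parallel transport along the loop, and by $h(v)$ the trace of the induced map of $E_x$. Thus $h(v)=1$ in case (i) and $h(v)=\det(\Id+A_v)$ in case (ii). In both cases
\begin{equation}\label{sign}
h(v)\geq0,\qquad\textrm{and}\qquad h(v)\geq1\ \textrm{ if }\ \|A_v-\Id\|\leq1,
\end{equation}
where $\|\cdot\|$ is the operator norm. This is the property which fails for spinors.

\subsection{A parametrix summed over geodesics}
Fix a smooth function $\chi:\rr\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Let $\theta(v)$ be the Jacobian of $\exp_x$ at $v$.

\begin{prop}\label{parametrix}
For every integer $N>n/2$ there is an integer $J$ with the following property. Assume that $0<r\leq\sigma$, that $\inj(M,g)\geq r$, and that $|\nabla^j\Rm|\leq\sigma^{-2-j}$ for $0\leq j\leq J$. Then for all $x\in M$ and $0<t\leq\sigma^2$ we have $\#\Gamma_x(\sigma)=O((\sigma/r)^n)$ and
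\[\begin{split}
(4\pi t)^{n/2}\,\tr H_t(x,x)=&\ \sum_{j<N}u_j(x)t^j+O\big((\sigma/r)^n(t/\sigma^2)^N\big)\\
&+\sum_{v\in\Gamma_x(\sigma)}\chi(|v|/\sigma)\,e^{-|v|^2/4t}\Big(\theta(v)^{-1/2}h(v)+O(t/\sigma^2)\Big).
\end{split}\]
The implied constants depend only on $n$, $N$ and $\xi$. For $|v|\leq\sigma$, the Jacobian $\theta(v)$ lies between two positive constants depending only on $n$.
\end{prop}
\begin{proof}
The statement is scale invariant, so we take $\sigma=1$. The sectional curvature then lies in $[-1,1]$. Hence $\exp_x$ is a local diffeomorphism on the ball $B_2\subset T_xM$ of radius $2$, and $\til g=\exp_x^*g$ is uniformly equivalent to the Euclidean metric there. This gives the bounds on $\theta$.

Let $y\in M$, and let $v$ be a preimage of $y$ with $|v|\leq1$. Lifting the radial geodesics of the embedded ball $B(y,r)$, we obtain a section $B(y,r)\to B_2$ of $\exp_x$ which sends $y$ to $v$. Two such sections which agree at one point coincide, so distinct preimages give sections with disjoint images. Since $\vol\, B(y,r)\geq cr^n$, we conclude that
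\begin{equation}\label{count}
\#\{v\in T_xM;\ |v|\leq1,\ \exp_xv=y\}\leq Cr^{-n}.
\end{equation}

Let $\til P$ be the pull-back of $P$ to $B_2$, and trivialize $\exp_x^*E$ by radial parallel transport. By the Jacobi equation and its analog for the connection form, any given number of derivatives of $\theta$ and of the coefficients of $\til P$ are uniformly bounded, provided $J$ is large enough. As in \cite[Section 2.5]{BGV}, define
\begin{align*}
\Phi_0=\theta^{-1/2}\,\Id,&&\Phi_j(v)=-\theta(v)^{-1/2}\int_0^1s^{j-1}\big(\theta^{1/2}\til P\Phi_{j-1}\big)(sv)\,ds,
\end{align*}
so that $\tr\,\Phi_j(0)=u_j(x)$, and set
\[q_t(v)=\chi(|v|)(4\pi t)^{-n/2}e^{-|v|^2/4t}\sum_{j<N}t^j\Phi_j(v).\]
For $J$ large, $\Phi_0,\dots,\Phi_{N-1}$ are uniformly bounded in $C^2$. By the transport equations, $(\pl_t+\til P)q_t$ is the sum of $\chi\,(4\pi t)^{-n/2}e^{-|v|^2/4t}t^{N-1}\til P\Phi_{N-1}$ and of terms containing derivatives of $\chi$. The latter are supported in $|v|\geq\frac12$, where the Gaussian is $O(t^\infty)$. Thus $|(\pl_t+\til P)q_t|\leq Ct^{N-1-n/2}$ for $t\leq1$.

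Now push $q_t$ forward to $M$:
\[Q_t(y)=\sum_{\exp_xv=y}q_t(v)\in{\rm Hom}(E_x,E_y).\]
In each term, $E_y$ is identified with $E_x$ by parallel transport along the geodesic defined by $v$. Since $q_t$ has compact support and $\exp_x$ is a local isometry, $Q_t$ is smooth and $(\pl_t+P)Q_t$ is the push-forward of $(\pl_t+\til P)q_t$. Moreover $Q_t\to\delta_x\,\Id$ as $t\to0$. Duhamel's formula gives
\[Q_t-H_t(\cdot,x)=\int_0^te^{-(t-s)P}(\pl_s+P)Q_s\,ds.\]
As $|W|\leq C$, the maximum principle shows that $e^{-sP}$ has norm at most $e^{Cs}$ on $L^\infty$. Together with \eqref{count} this yields $|Q_t-H_t(\cdot,x)|\leq Cr^{-n}t^{N-n/2}$. It remains to take the trace at $y=x$ and to separate the term $v=0$ from the others.
\end{proof}

\subsection{A lower bound on the injectivity radius}
We use two facts about short loops, which are proved in Appendix \ref{appA}. A definite proportion of the short loops have holonomy close to the identity (Lemma \ref{holonomy}), and a short closed geodesic produces short loops at all nearby points (Lemma \ref{nearby}).

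\begin{proof}[Proof of Theorem \ref{th2}(a)]
It suffices to prove the bound on the injectivity radius, since the bounds on $\nabla^j\Rm$ then follow from \eqref{Linfty}. Suppose that it fails for some $\delta>0$. Then there is a sequence in $\cF$ along which $r:=\inj(M,g)$ satisfies $r/\rho^{1+\delta}\to0$. In particular $r\to0$. All assertions below are made far enough along this sequence, with constants independent of $(M,g)$.

\emph{Step 1: an intermediate scale.} Define $\alpha\in(0,\frac12)$ by $1-2\alpha=(1+\delta)^{-1}$, so that $\rho\geq r^{1-2\alpha}$. Fix an integer $N$ with $N\alpha\geq2n+1$, and put
\[\sigma:=r^{1-\alpha}\leq r^\alpha\rho.\]
By \eqref{Linfty} with $\eta=\alpha$,
\[|\nabla^j\Rm|\leq C_jr^{-\alpha}\rho^{-2-j}\leq C_jr^{\alpha}\sigma^{-2-j}.\]
Since $r^\alpha\to0$, the hypotheses of Proposition \ref{parametrix} are satisfied. Consider the nondecreasing function
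\[F(s):=\int_M\#\Gamma_x(s)\dv(x),\qquad 0<s\leq\sigma.\]
(The integrand is upper semicontinuous, hence measurable.) Proposition \ref{parametrix} and the volume bound give the first of the inequalities
\begin{align}\label{Fbounds}
F(\sigma)\leq Cr^{-n},&&F(3r)\geq cr^n,
\end{align}
and Lemma \ref{nearby} gives the second.

\emph{Step 2: the remainder of the heat expansion.} Let $r\leq s\leq r^{1-\alpha/2}$ and $t=s^2$, so that $t\leq t/\sigma^2\leq r^\alpha$. Integrate the formula of Proposition \ref{parametrix} over $M$ and compare with \eqref{uha}. The terms $a_jt^j$ cancel, and both remainders are $O(r^{N\alpha-n})=O(r^{n+1})$. With $w(v)=\chi(|v|/\sigma)e^{-|v|^2/4s^2}$, we obtain
\begin{equation}\label{key}
\int_M\sum_{v\in\Gamma_x(\sigma)}w(v)\,\theta(v)^{-1/2}h(v)\dv\leq Cr^\alpha\int_M\sum_{v\in\Gamma_x(\sigma)}w(v)\dv+Cr^{n+1}.
\end{equation}

By \eqref{sign}, every term on the left is nonnegative. Lemma \ref{holonomy} provides at least $\#\Gamma_x(s)/b$ loops with $|v|\leq bs$ and $h(v)\geq1$. Since $bs\leq\sigma/2$, these loops satisfy $w(v)\geq e^{-b^2/4}$. The left hand side of \eqref{key} is therefore at least $cF(s)$.

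To estimate the right hand side, put $L=\log(1/r)$. The loops with $|v|\leq Ls$ contribute at most $F(Ls)$ to the integral. The others contribute at most $e^{-L^2/4}F(\sigma)$, which is $O(r^{n+1})$ by \eqref{Fbounds}. We have shown that
\begin{equation}\label{recursion}
F(s)\leq Cr^\alpha F(Ls)+Cr^{n+1}\qquad\textrm{for }r\leq s\leq r^{1-\alpha/2}.
\end{equation}

\emph{Step 3: iteration.} Since $3rL^N\leq r^{1-\alpha/2}$, we may apply \eqref{recursion} $N$ times, starting from $s=3r$. This gives
\[F(3r)\leq Cr^{N\alpha}F(\sigma)+Cr^{n+1}\leq Cr^{n+1}.\]
As $r\to0$, this contradicts the lower bound in \eqref{Fbounds}.
\end{proof}

\section{Compactness for Laplace and Dirac operators}

We use the Cheeger--Gromov compactness theorem in the following form (see \cite[Theorem 2.3]{Ha2}). A family of closed $n$-manifolds is relatively compact if the volume and each $|\nabla^j\Rm|$ are bounded above and the injectivity radius is bounded below. Indeed, by packing balls, these bounds control the number of components and the diameter of each of them. A relatively compact family contains finitely many diffeomorphism types by definition.

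\subsection{Integral bounds on the curvature}

\begin{proof}[Proof of Theorem \ref{th2}(b)]
Choose $\delta>0$ with $n(1+\delta)<2p$, and let $x_0$ be a point where $|\Rm|$ is maximal. If $\rho\leq\frac12$, then $|\Rm|(x_0)\geq\frac12\rho^{-2}$. By part (a) we have $|\nabla\Rm|\leq C\rho^{-3-\delta}$. For a small uniform $c>0$, it follows that $|\Rm|\geq\frac14\rho^{-2}$ on $B(x_0,c\rho^{1+\delta})$, and the radius of this ball is less than $\min(\inj(M,g),\rho)$. Hence
\[\int_M|\Rm|^p\dv\geq c'\rho^{\,n(1+\delta)-2p}.\]
The exponent is negative, so $\rho$ is bounded below on $\cF$. Part (a) now bounds the injectivity radius from below and each $|\nabla^j\Rm|$ from above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Suppose that $\cF$ has uniform heat asymptotics. By \eqref{u2}, the bound on $a_2$ is a bound on $\int_M|\Rm|^2\dv$. Since $2>3/2$, Theorem \ref{th2}(b) shows that $\cF$ is relatively compact.

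Conversely, on a relatively compact family the volume and each $|\nabla^j\Rm|$ are bounded above, and the injectivity radius is bounded below. Given a large $N$, apply Proposition \ref{parametrix} with $r=\sigma$ a small constant. The sets $\Gamma_x(\sigma)$ are empty, so \eqref{uha} holds for $t\leq\sigma^2$. It extends to $\sigma^2\leq t\leq1$ because $P$ is uniformly bounded below. This proves (1).

An isospectral set is relatively compact by (1). It contains its limits, since each eigenvalue is continuous under $C^\infty$ convergence of the metric. This proves (2).
\end{proof}

\subsection{Connection Laplacians on tensors}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $P_N=\nabla^*\nabla$ on $TM^{\otimes N}$, so that $P_0=\Delta$. Since $2m>n/2$, Theorem \ref{th2}(b) and the continuity of eigenvalues reduce the corollary to a bound on $\int_M|\Rm|^{2m}\dv$.

For the operator $\nabla^*\nabla$ on any bundle with connection, $u_{2m}$ is the trace of a universal noncommutative polynomial in the tensors $\nabla^i\Omega$ and $\nabla^i\Rm$. Its coefficients do not depend on the bundle, and it has total weight $4m$ if these tensors are given weight $i+2$, see \cite{Gi2}. A monomial thus contains at most $2m$ factors $\nabla^i\Omega$. If it contains exactly $2m$, then it contains no derivative and no factor $\Rm$. Let $U(\Omega)$ be the sum of the monomials of this last kind.

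Let $X_1,\dots,X_q\in\mathfrak{so}(n)$ act on $(\rr^n)^{\otimes N}$ as derivations. The normalized trace of their product is
\[\sum_{\Pi}N(N-1)\cdots(N-|\Pi|+1)\prod_{B\in\Pi}\frac1n\tr\Big(\prod_{i\in B}X_i\Big),\]
where $\Pi$ runs over the partitions of $\{1,\dots,q\}$ and $|\Pi|$ is the number of blocks. Partitions containing a singleton contribute zero. This is therefore a polynomial in $N$ of degree at most $q/2$, and for even $q$ the coefficient of $N^{q/2}$ is the sum over pairings.

It follows that $n^{-N}a_{2m}(P_N)$ is a polynomial of degree at most $m$ in $N\geq0$. Its coefficient $I$ of $N^m$ is determined by the values at $N=0,\dots,m$, hence by the given spectra. To compute $I$, fix an orthonormal frame at a point. Let $Z_{ef}$, $1\leq e,f\leq n$, be independent standard Gaussian variables, and define a random $2$-form by $\omega_{ab}=n^{-1/2}\sum_{e,f}R_{abef}Z_{ef}$. The curvature of $TM$ satisfies
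\[\frac1n\tr(\Omega_{ab}\Omega_{cd})=-\frac1n\sum_{e,f}R_{abef}R_{cdef}=\mathbb E\big[(i\omega_{ab})(i\omega_{cd})\big].\]
By Wick's formula, $I=\int_M\mathbb E\,U(i\omega)\dv$.

The number $U(i\omega)$ is the invariant $u_{2m}$ of a line bundle with constant curvature $i\omega$ over flat $\rr^n$. Let $\pm i\lambda_k$ be the eigenvalues of $\omega$. By Mehler's formula \cite[Section 4.2]{BGV}, $U(i\omega)$ is the coefficient of $t^{2m}$ in
\[\prod_k\frac{t\lambda_k}{\sinh t\lambda_k}=\prod_k\prod_{l\geq1}\Big(1+\frac{t^2\lambda_k^2}{\pi^2l^2}\Big)^{-1}.\]
All contributions to this coefficient have the sign $(-1)^m$. Therefore
\[(-1)^mU(i\omega)\geq\pi^{-2m}\sum_k\lambda_k^{2m}\geq c|\omega|^{2m}.\]
Finally $\mathbb E|\omega|^{2m}\geq(\mathbb E|\omega|^2)^m=n^{-m}|\Rm|^{2m}$, so that $\int_M|\Rm|^{2m}\dv\leq C|I|$.
\end{proof}

\subsection{The spin Dirac operator}
By \eqref{u2}, the invariant $a_2$ of $D^2$ controls only the trace-free Ricci tensor, and the scalar curvature needs a separate argument.

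\begin{proof}[Proof of Theorem \ref{th4}]
The condition is clearly necessary. Assume that $\inj(M,g)\geq\iota>0$ on the family. By \eqref{Linfty} it suffices to bound $\rho$ from below, so suppose that $\rho\to0$ along a sequence.

By \eqref{u2}, $\|\Rico\|_{L^2}$ is constant. Using \eqref{ham2} and \eqref{L2} with $k\geq\max(k_0,60)$, we get
\[\|\nabla^i\Rico\|_{L^2}\leq C\rho^{-i-1/10},\qquad 0\leq i\leq3.\]
Since $\rho<\iota$, normal coordinates on balls of radius $\rho$ are uniformly bi-Lipschitz. For a tensor $T$, apply the embeddings $W^{1,2}\subset L^6$ and $W^{1,6}\subset L^\infty$ on these balls to $|T|$ and $|\nabla T|$. This gives
\[\|T\|_{L^\infty}\leq C\sum_{i\leq2}\rho^{i-3/2}\|\nabla^iT\|_{L^2}.\]
Take $T=\Rico$ and $T=\nabla\Rico$. The contracted Bianchi identity expresses $d\,\scal$ as a multiple of the divergence of $\Rico$, so
\begin{align*}|\Rico|\leq C\rho^{-8/5},&&|d\,\scal|\leq C\rho^{-13/5}.\end{align*}

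Let $x_0$ be a maximum point of $|\Rm|$ and put $\kappa=\scal(x_0)/6$. Since $|\Rm|^2=4|\Rico|^2+\frac13\scal^2$, the number $|\kappa|$ is comparable to $\rho^{-2}$. On the ball $B=B(x_0,\rho^{4/5})$ the scalar curvature varies by $O(\rho^{-9/5})$. All sectional curvatures on $B$ are therefore equal to $\kappa(1+o(1))$.

If $\kappa>0$, the geodesics from $x_0$ have conjugate points at distance $O(\rho)$, which contradicts $\inj(M,g)\geq\iota$. If $\kappa<0$, then since $B$ is embedded, Rauch's theorem gives $\vol(B)\geq c\rho^3\exp(c\rho^{-1/5})$. This tends to infinity, whereas the volume of $M$ is fixed.
\end{proof}

\appendix
\section{Short geodesic loops}\label{appA}

Throughout this appendix, $(M,g)$ is a closed $n$-manifold with $|\Rm|\leq\sigma^{-2}$. The first lemma uses Gromov's product of short loops, for which we refer to \cite[Chapter 2]{BK} and \cite[Section 4]{CGT}.

\begin{lemma}\label{holonomy}
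There is $b=b(n)\geq2$ with the following property. For $x\in M$ and $s\leq\sigma/b^2$, the number of $v\in\Gamma_x(bs)$ with $\|A_v-\Id\|\leq1$ is at least $\#\Gamma_x(s)/b$.
\end{lemma}
\begin{proof}
Take $\sigma=1$, equip the unit ball of $T_xM$ with the metric $\exp_x^*g$, and put $G(s)=\Gamma_x(s)\cup\{0\}$ and $A_0=\Id$. For $v\in G(1/10)$ and $|w|<1/2$, let $T_vw$ be the endpoint of the lift, starting at $v$, of the path $[0,1]\ni u\mapsto\exp_x(uw)$. Then $T_v$ is a local isometry, and
\begin{align*}\exp_x\circ T_v=\exp_x,&&T_v0=v,&&|T_vw|\leq|v|+|w|.\end{align*}
By uniqueness of lifts, $T_v$ has no fixed point unless $v=0$. If $\bar v$ denotes the reversed loop, then $T_{\bar v}T_v=\Id$ on the ball of radius $1/4$, so $T_v$ is injective there. When $w$ is also a short loop, the geodesic triangle with vertices $0$, $v$, $T_vw$ bounds a surface of area $O((|v|+|w|)^2)$. Hence
\begin{equation}\label{product}
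A_{T_vw}=A_wA_v+O\big((|v|+|w|)^2\big).
\end{equation}

Partition ${\rm O}(T_xM)$ into $\mu=\mu(n)$ sets of diameter at most $1/2$. Take $b\geq4\mu$ large. All the loops below then have length at most $4\mu s\leq1/b$.

We may assume that $\Gamma_x(s)$ contains an element $v$. The points $T_v^i0$, $0\leq i\leq2\mu$, belong to $G(2\mu s)$, and they are distinct. Otherwise $T_v$ would permute a finite set contained in a small convex ball, and would fix its center of mass. Therefore
\[\#G(2\mu s)\geq\max\big(2\mu,\#\Gamma_x(s)\big).\]
By the pigeonhole principle, there are $k\geq\max(2,\#\Gamma_x(s)/\mu)$ distinct elements $w_1,\dots,w_k$ of $G(2\mu s)$ whose holonomies lie in the same set of the partition. The $k$ elements $T_{\bar w_1}w_i$ of $G(4\mu s)$ are distinct, so at least $k-1\geq k/2$ of them are nonzero. By \eqref{product} their holonomies equal $A_{w_i}A_{w_1}^{-1}+O(b^{-2})$, and so lie within distance $1$ of the identity.
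\end{proof}

\begin{lemma}\label{nearby}
If $r=\inj(M,g)\leq\sigma/10$, then $\Gamma_x(3r)$ is nonempty for all $x$ in a set of volume at least $c(n)r^n$.
\end{lemma}
\begin{proof}
The conjugate radius is at least $\pi\sigma$. By Klingenberg's lemma there is therefore a closed geodesic $\gamma$ of length $2r$. The ball $B(\gamma(0),r/2)$ has volume at least $c(n)r^n$. Let $x$ be a point of this ball, so that $\gamma\subset B(x,3r/2)$. If $\Gamma_x(3r)$ were empty, the injectivity radius at $x$ would exceed $3r/2$. By Hessian comparison, $d(x,\cdot)^2$ would then be smooth and strictly convex along the closed geodesic $\gamma$, which is impossible.
\end{proof}

\end{document}
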